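\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Automorphic complementary series of $GSp(4)$]{Automorphic Complementary Series of $GSp(4)$ and the Laplacian on Hyperbolic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11F70; Secondary 11F30, 11F72, 11F75}

\begin{abstract}
We show that a cuspidal representation of $GL(4)$ of symplectic type, over any number field, has all its local exponents smaller than $1/3$. The previous bound was $9/22$. This applies to the Ramanujan and Selberg conjectures for $GSp(4)$.

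Over $\Q$ we prove a stronger bound, summed over the primes. It implies that in the moments of order $8$ to $18$ of the Hecke eigenvalues of a Maass form, the Kim--Sarnak exponent $7/64$ may be replaced by $1/10$.

Using Arthur's classification, we deduce that on a closed congruence hyperbolic $4$-manifold every non-zero eigenvalue of the Laplacian on forms, of any degree, exceeds $5/36$.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Sel} proved that the first non-zero eigenvalue of a congruence quotient of the upper half plane is at least $3/16$, and he conjectured the bound $1/4$. The best known constant, due to Kim and Sarnak \cite[Appendix 2]{K1}, is
\[\frac14-\Big(\frac{7}{64}\Big)^2.\]
Clozel \cite{Cl} obtained a uniform gap for the Laplacian on functions on the congruence quotients of any symmetric space of non-compact type.

For differential forms on congruence hyperbolic manifolds, a uniform gap was conjectured by Bergeron \cite{Be}. Speh and Venkataramana \cite{SV} reduced this conjecture to the middle degree, and Bergeron and Clozel \cite{BC} deduced it from Arthur's classification \cite{Ar}. What remains is the size of the gap in the middle degree, where the analogue of Selberg's conjecture is the following.

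\begin{conjecture}\label{conj}
On a closed congruence hyperbolic manifold of even dimension, every non-zero eigenvalue $\lambda$ of the Laplacian on forms satisfies $\lambda\geq 1/4$.
\end{conjecture}

In dimension $4$, the argument of \cite{BC} and the best bound for $GL(4)$ give $\lambda\geq 10/121=0.082\ldots$. In this paper we obtain $\lambda>5/36=0.138\ldots$ (Theorem \ref{laplacian}). It follows from a new bound towards the Ramanujan conjecture, which we now describe.

Let $F$ be a number field and $\pi$ a cuspidal representation of $GL_n(\A_F)$. Cuspidal representations and Hecke characters are always unitary. The Langlands parameter of $\pi$ at a place $v$ has the form
\[\phi(\pi_v)=\bigoplus_j\delta_j\otimes|\cdot|_v^{t_j},\]
with $\delta_j$ tempered and $t_j$ real. The numbers $t_j$, repeated $\dim\delta_j$ times, are the {\bf exponents} of $\pi_v$. They are symmetric about $0$ and lie in $(-\frac12,\frac12)$, since $\pi_v$ is unitary and generic. Denote the largest by $\theta(\pi_v)$. The Ramanujan conjecture asserts that $\theta(\pi_v)=0$. For $n=4$ one knows $\theta(\pi_v)\leq 9/22$, by Kim and Sarnak over $\Q$ and by Blomer and Brumley \cite{BB} in general.

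For $n=4$, Kim \cite{K1} showed that $\wedge^2\pi$ is an isobaric sum of cuspidal representations. We call $\pi$ {\bf symplectic} if one of the summands is a Hecke character $\omega$, so that
\begin{equation}\label{wedge}
\wedge^2\pi=\omega\boxplus\tau
\end{equation}
with $\tau$ on $GL_5$. Equivalently, $L^S(s,\pi,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$. The main theorem is the following.

\begin{theorem}\label{mainth}
Let $\pi$ be a symplectic cuspidal representation of $GL_4(\A_F)$. Then at every place $v$ of $F$,
\[\theta(\pi_v)<\frac13.\]
\end{theorem}

\begin{remark}
A globally generic cuspidal representation of $GSp_4(\A_F)$ transfers either to such a $\pi$ or to a sum of two cuspidal representations of $GL_2$ (\cite{AS}). Its spinor Satake parameters at an unramified place $v$ therefore satisfy $q_v^{-1/3}<|\alpha|<q_v^{1/3}$.
\end{remark}

Over $\Q$, Theorem \ref{mainth} says that each of the numbers $p^{6\theta(\pi_p)-2}$ is less than $1$. We show that they are almost summable.

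\begin{theorem}\label{mean}
Let $\pi$ be a symplectic cuspidal representation of $GL_4(\A_\Q)$. Then for every $\eps>0$,
\[\sum_p p^{\,6\theta(\pi_p)-2-\eps}<\infty.\]
\end{theorem}

For a symmetric cube, this gives new information about $GL_2$.

\begin{corollary}
Let $\lambda_f(n)$ be the normalised Hecke eigenvalues of a Maass newform $f$. For $8\leq k\leq18$ and $\eps>0$,
\[\sum_{n\leq x}|\lambda_f(n)|^k\ll_{f,\eps}x^{1+\frac{k-8}{10}+\eps}.\]
\end{corollary}

The eighth moment and the Kim--Sarnak bound give the same estimate with $7/64$ in place of $1/10$.

The closest earlier work is that of Kim and Shahidi \cite{KS2}. They obtained the exponent $1/9$ for $GL_2$ from an Eisenstein series on $E_8$ built from $\Sym^3$ and $\Sym^4$, using a principle of Shahidi \cite{Sh2}. The proof of Theorem \ref{mainth} follows their method. The new point is that the pair $(\Sym^3,\Sym^4)$ can be replaced by any pair $(\pi,\tau)$ as in (\ref{wedge}). For Theorem \ref{mean} we apply a classical mean value argument to the logarithm of the same $L$-function. These results fall short of Conjecture \ref{conj}, and they do not improve the pointwise exponent $7/64$.

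\medskip

We now deduce the statement on Laplacians. Let $F\neq\Q$ be totally real. Let $q$ be a quadratic form in five variables over $F$, of signature $(4,1)$ at one real place $v_0$ and definite at the others. Let $\Gamma\subset SO(q)(F)$ be a torsion-free congruence subgroup and $X$ the hyperbolic $4$-space.

We use the following consequence of Arthur's classification (\cite{Ar}; see \cite{BC} for the passage to $SO(q)$). The infinitesimal character at $v_0$ of an automorphic representation of $SO(q)$, viewed as a multiset $\{\pm x,\pm y\}$, is that of a parameter
\[\boxplus_j\ \mu_j\boxtimes[b_j],\qquad\sum_j m_jb_j=4,\]
of symplectic type, with $\mu_j$ cuspidal on $GL_{m_j}$. Here $[b]$ replaces each entry $z$ of the infinitesimal character by $z+\frac{b-1}2,\,z+\frac{b-3}2,\ldots,z-\frac{b-1}2$. In particular, either $m_j\leq2$, or $m_j=4$ and $\mu_j$ is symplectic. This is our only use of \cite{Ar}. Theorem \ref{laplacian} therefore depends, as \cite{BC} does, on the stabilisation of the twisted trace formula; the other results do not.

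Suppose that $0<\lambda<1/4$ is an eigenvalue on $\Omega^i(\Gamma\bs X)$. It comes from an irreducible representation of $SO_0(4,1)$ having a $K$-type in common with $\wedge^i\mathfrak p$. This representation embeds in a principal series induced from the trivial or the standard representation of $SO(3)$. By Kuga's lemma its infinitesimal character is
\[\{\pm s,\pm\tfrac12\}\ \text{ with }\lambda=\tfrac94-s^2,\qquad\text{or}\qquad\{\pm s,\pm\tfrac32\}\ \text{ with }\lambda=\tfrac14-s^2.\]
We may take $\sqrt2<s<\frac32$ in the first case and $0<s<\frac12$ in the second. In both cases exactly two entries lie outside $\frac12\Z$.

The parameter of $\mu_j$ at $v_0$ is a sum of terms $\delta\otimes|\cdot|^z$ with $|\re z|<\frac12$. Either $\delta$ is a sign character, which contributes the entry $z$, or it has dimension two and contributes $z\pm\frac l2$ with $l\in\Z$. Consider a term which gives rise to the entry $s$. Then $z$ is real and $z\notin\frac12\Z$. By unitarity, $\delta\otimes|\cdot|^{-z}$ is another term of the same parameter. Together they give $2b_j\dim\delta$ entries outside $\frac12\Z$. Hence $b_j=\dim\delta=1$ and $s=z$.

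It follows that $s\leq\theta(\mu_{j,v_0})$. This is at most $7/64$ if $m_j\leq2$ by \cite{BB}, and less than $1/3$ if $m_j=4$ by Theorem \ref{mainth}. So we are in the second case, and $\lambda>\frac14-\frac19$. We have obtained:

\begin{theorem}\label{laplacian}
For every $i$, the non-zero eigenvalues $\lambda$ of the Laplacian on $\Omega^i(\Gamma\bs X)$ satisfy
\[\lambda>\frac5{36}.\]
\end{theorem}

\section{Proofs}

We proceed in five steps. We use that if $\sigma$ is an isobaric sum of cuspidal representations over $\Q$, with Satake parameters $\sigma_p$, then
\begin{equation}\label{RS}
\sum_p|\tr\sigma_p|^2p^{-1-\eps}<\infty
\end{equation}
by Rankin--Selberg theory \cite{JS}. Ramified primes are omitted from such sums. A character of $F_v^\times$ is called unramified if it is trivial on the maximal compact subgroup $U_v$, also when $v$ is archimedean.

\medskip

\noindent{\bf (1) The exponents.} Let $\pi$ and $\tau$ be as in (\ref{wedge}). Write the exponents of $\pi_v$ as $\pm a,\pm b$ with $a\geq b\geq0$, so that $a=\theta(\pi_v)$. The lift $\wedge^2\pi$ is compatible with the local Langlands correspondence at every place (\cite{K1}, \cite{He}). Hence the exponents of $\tau_v$ are
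\[a+b,\quad a-b,\quad0,\quad-(a-b),\quad-(a+b).\]
In particular $a+b<\frac12$.

The largest exponent of $\wedge^2\phi(\tau_v)$ is $2a$, and its other nine exponents are at most $a+b$. Put
\[\rho_v=\phi(\pi_v)\otimes\wedge^2\phi(\tau_v).\]
Its extreme exponents are $\pm3a$, and they have multiplicity one if $a>b$. In that case $\rho_v$ has a one-dimensional direct summand
\begin{equation}\label{top}
\nu\,|\cdot|_v^{-3a},\qquad\nu\text{ a unitary character of }F_v^\times.
\end{equation}

Suppose that $\tau$ is not cuspidal, say $\tau=\boxplus_j\tau_j$. Then $\wedge^2\tau$ is the sum of the $\wedge^2\tau_j$ and of the $\tau_j\boxtimes\tau_l$ with $j<l$. Apart from twists, duals and central characters, this involves only the exterior square on $GL_4$ and the tensor products on $GL_2\times GL_2$ and $GL_2\times GL_3$. These lifts are isobaric sums of cuspidal representations and are compatible with the local correspondence at all places (\cite{K1}, \cite{He}, \cite{Ra}, \cite{KS1}). Therefore
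\begin{equation}\label{noncusp}
\text{if $\tau$ is not cuspidal, then $\wedge^2\tau$ is automorphic and $2a<\tfrac12$.}
\end{equation}

\medskip

\noindent{\bf (2) The Eisenstein series on $E_8$.} Now let $\pi$ and $\tau$ be cuspidal, on $GL_4$ and $GL_5$. Let $G$ be the split group of type $E_8$ over $F$. Let $P=MN$ be the maximal parabolic subgroup obtained by removing the simple root $\alpha_5$ in Bourbaki's numbering. The derived group of $M$ is $SL_4\times SL_5$. The dual group of $M$ acts on the Lie algebra of the dual of $N$ by $r_1\oplus\cdots\oplus r_5$, where the $r_i$ have dimensions $40,30,20,10,4$. With suitable identifications, $r_1$ restricts to $\mathrm{std}\otimes\wedge^2$ on $SL_4\times SL_5$.

The inclusion of $SL_4\times SL_5$ in $GL_4\times GL_5$ extends to a homomorphism from $M$. Pulling back $\pi\otimes\tau$ gives a globally generic cuspidal representation of $M(\A_F)$. It is irreducible: the centre of $M$ is $GL_1$, so $M(F_w)$ surjects onto $PGL_4(F_w)\times PGL_5(F_w)$ at each place $w$.

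We may twist this representation by a Hecke character $\chi$ composed with the fundamental weight of $P$. This twists $r_1$ by $\chi$. So for every Hecke character $\eta$ there is a twist $\Sigma_\eta$ whose local parameters, composed with $r_1$, are the $\rho_w\otimes\eta_w$.

Let $L(s,\Sigma_\eta,r_i)=\prod_wL_w(s,\Sigma_\eta,r_i)$ be Shahidi's completed $L$-functions. Let $S$ be a finite set of places containing the archimedean and ramified ones, and write $L^S$ for the product over $w\notin S$. We recall the following facts.

\begin{itemize}
\item[(a)] The local factors have no zeros. They are the Artin factors of the Langlands parameter when $w$ is archimedean or the local component has an Iwahori-fixed vector. The standard functional equation holds (\cite{Sh3}; see \cite[\S1]{KS1}).

\item[(b)] Fix $\eta_0$ and a finite place $u$. There is an integer $e\geq1$ with the following property. If $\chi$ is sufficiently ramified at $u$ and $\eta=\eta_0\chi^e$, then the Eisenstein series induced from $\Sigma_\eta$ is holomorphic for $\re s\geq0$, and every $L(s,\Sigma_\eta,r_i)$ is entire and bounded in vertical strips. This is \cite[Proposition 2.1 and its proof]{KS1} together with \cite{GS}. The local hypothesis on normalised intertwining operators made there is proved in \cite{K2} for Levi subgroups such as ours, whose simple factors are of type $A$.

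\item[(c)] The Whittaker coefficient of the Eisenstein series equals
\[\prod_{w\in S}W_w(s)\cdot\prod_{i=1}^5L^S(1+is,\Sigma_\eta,r_i)^{-1}.\]
The local Whittaker functions $W_w(s)$ are entire. For any given $s$, the section may be chosen so that none of them vanishes (\cite{Sh1}, \cite{Sh2}).
\end{itemize}

The next statement is the principle used in \cite{Sh2} and \cite{KS2}. We include its proof.

\begin{proposition}\label{LS}
Let $\eta$ be as in {\rm(b)}. In the half plane $\re s\geq1$, the function $L^S(s,\Sigma_\eta,r_1)$ has no zeros, and no local factor $L_w(s,\Sigma_\eta,r_1)$ has a pole.
\end{proposition}

\begin{proof}
By (a) and (b), each $L^S(s,\Sigma_\eta,r_i)$ is entire. By (b) and (c), the product $\prod_iL^S(1+is,\Sigma_\eta,r_i)$ has no zeros for $\re s\geq0$. Hence none of its factors has a zero there, which is the first assertion.

It follows that
\[\prod_{w\in S}L_w(s,\Sigma_\eta,r_1)=\frac{L(s,\Sigma_\eta,r_1)}{L^S(s,\Sigma_\eta,r_1)}\]
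is holomorphic for $\re s\geq1$. The factors on the left have no zeros, so each is holomorphic there. Finally, $S$ may be enlarged to contain any given place.
\end{proof}

\medskip

\noindent{\bf (3) Proof of Theorem \ref{mainth}.} Suppose that $a=\theta(\pi_v)\geq\frac13$.

If $v$ is finite, we first reduce to the case where $\phi(\pi_v)$ is trivial on inertia. There is a finite solvable extension of $F$, with a place above $v$, over which the parameter has this property. Apply cyclic base change \cite{AC} along a chain of extensions of prime degree. The exponents above $v$ do not change, and (\ref{wedge}) persists. If $\pi$ ceased to be cuspidal at some stage, it would become a sum of two cuspidal representations of $GL_2$. That would give $a\leq7/64$ by \cite{BB}. So $\pi$ stays cuspidal and symplectic, and we may replace $F$ by the extension.

By (\ref{noncusp}), $\tau$ is cuspidal. Since $a+b<\frac12$, we have $b<\frac16<a$. Thus $\rho_v$ has the direct summand (\ref{top}).

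Choose a finite place $u\neq v$. The compact group $U_v\times U_u$ embeds in the id\`ele class group, so each of its characters extends to a Hecke character. We may therefore choose $\eta_0$ such that $\nu\eta_{0,v}$ is unramified. We may then choose $\chi$ unramified at $v$ and as ramified at $u$ as (b) requires. Put $\eta=\eta_0\chi^e$, so that $\nu\eta_v=|\cdot|_v^{iy}$ for some real $y$.

If $v$ is finite, then $\nu$, $\eta_v$ and the central characters of $\pi_v$ and $\tau_v$ are unramified. So $\Sigma_\eta$ has an Iwahori-fixed vector at $v$. In all cases (a) shows that $L_v(s,\Sigma_\eta,r_1)$ is the Artin factor of $\rho_v\otimes\eta_v$. It is thus the product of
\[\zeta_v(s+iy-3a)\]
and a function without zeros, where $\zeta_v$ is the local factor of the completed zeta function of $F$. Hence it has a pole with real part $3a\geq1$. This contradicts Proposition \ref{LS}. \qed

\medskip

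\noindent{\bf (4) Proof of Theorem \ref{mean}.} Here $F=\Q$. We first show that
\begin{equation}\label{traces}
\sum_p|\tr\pi_p|^2\,|\tr\wedge^2\tau_p|^2\,p^{-2-\eps}<\infty\qquad\text{for all }\eps>0.
\end{equation}
If $\tau$ is not cuspidal, this follows from (\ref{noncusp}), (\ref{RS}) and the bound $|\tr\pi_p|^2\leq16p$.

Let $\tau$ be cuspidal. Choose $\eta$ as in (b) and put $Z(s)=L^S(s,\Sigma_\eta,r_1)$. By Theorem \ref{mainth} the inverse roots of its Euler factor at $p$ have modulus less than $p$. So for $\re s>2$,
\[\log Z(s)=\sum_nc(n)n^{-s},\qquad|c(n)|\leq40n,\]
and $|c(p)|=|\tr\pi_p|\,|\tr\wedge^2\tau_p|$ for $p\notin S$.

By (b) and Stirling's formula, $Z$ is entire and grows at most exponentially in vertical strips. It is bounded on $\re s=3$. By the functional equation it grows polynomially on a line far to the left. The Phragm\'en--Lindel\"of principle then shows that it grows polynomially in between.

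By Proposition \ref{LS}, $\log Z$ is holomorphic for $\re s\geq1$. Let $0<\eps<\frac12$. The Borel--Carath\'eodory inequality on the discs of centre $3+it$ and radii $2$ and $2-\eps$ gives
\begin{equation}\label{log}
\log Z(\sigma+it)\ll_\eps\log(2+|t|)\qquad(\sigma\geq1+\eps).
\end{equation}

For $Y\geq2$ put $d_n=c(n)e^{-n/Y}n^{-1-2\eps}$. Then
\[\sum_nd_nn^{-it}=\frac1{2\pi i}\int_{\re z=2}\log Z(1+2\eps+it+z)\,\Gamma(z)Y^z\,dz.\]
Move the contour to $\re z=-\eps$, past the pole at $z=0$. By (\ref{log}) the sum is $O_\eps(\log(2+|t|))$, uniformly in $Y$. On the other hand, the mean value theorem of Montgomery and Vaughan \cite{MV} gives
\[\int_0^T\Big|\sum_nd_nn^{-it}\Big|^2dt=T\sum_n|d_n|^2+O\Big(\sum_nn|d_n|^2\Big).\]
The error term is $O(Y^2)$, since $|d_n|\leq40e^{-n/Y}$. Taking $T=Y^2$, we get
\[\sum_{n\leq Y}|c(n)|^2n^{-2-4\eps}\ll_\eps(\log Y)^2.\]
Therefore $\sum_n|c(n)|^2n^{-2-5\eps}$ converges. As $\eps$ is arbitrary, (\ref{traces}) follows.

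It remains to pass from traces to exponents. Let $a,b$ be as in step (1), at an unramified prime $p$.

If $p^{a-b}\geq20$, then step (1) gives
\[|\tr\pi_p|\geq p^a-3p^b\geq\tfrac12p^a,\qquad|\tr\wedge^2\tau_p|\geq p^{2a}-9p^{a+b}\geq\tfrac12p^{2a}.\]
The sum of $p^{6a-2-\eps}$ over these primes converges by (\ref{traces}).

If $p^{a-b}<20$, then $|\tr\wedge^2\pi_p|\geq p^{a+b}-100$ and $p^{2a}\leq20p^{a+b}$. Hence
\[p^{6a}\leq p\cdot p^{4a}\ll p\,\big(1+|\tr\wedge^2\pi_p|^2\big).\]
The sum over these primes converges by (\ref{RS}) applied to $\wedge^2\pi$. \qed

\medskip

\noindent{\bf (5) Proof of the Corollary.} Let $\sigma$ be the cuspidal representation of $GL_2(\A_\Q)$ generated by $f$, let $\omega$ be its central character, and put $\theta_p=\theta(\sigma_p)$. We claim that
\begin{equation}\label{eighteen}
\sum_pp^{18\theta_p-2-\eps}<\infty.
\end{equation}
If $\Sym^3\sigma$ is not cuspidal, then $\sigma$ is dihedral or tetrahedral, hence tempered (\cite{KS1}), and the claim is clear. Otherwise $\Sym^3\sigma$ is symplectic, because
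\[\wedge^2\Sym^3\sigma=\omega^3\boxplus(\Sym^4\sigma\otimes\omega)\]
by \cite{K1}. Its largest exponent at $p$ is $3\theta_p$, so (\ref{eighteen}) is Theorem \ref{mean}.

Put $x_p=p^{18\theta_p-2-\eps}$. Since $\theta_p<1/9$, we have $x_p\leq2^{-\eps}$. As $|\lambda_f(p^j)|\leq(j+1)p^{j\theta_p}$,
\[\sum_n\frac{|\lambda_f(n)|^{18}}{n^{2+\eps}}\leq\prod_p\ \sum_{j\geq0}(j+1)^{18}x_p^j=\prod_p\big(1+O_\eps(x_p)\big)<\infty.\]
This is the case $k=18$.

The case $k=8$ follows in the same way from the convergence of $\sum_pp^{8\theta_p-1-\eps}$. That convergence is (\ref{RS}) for $\Sym^4\sigma$, since $p^{4\theta_p}\ll1+|\tr\Sym^4\sigma_p|$. H\"older's inequality gives the intermediate values of $k$. \qed

\end{document}
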